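\documentclass[a4paper,11pt]{amsart}
\usepackage[margin=2.5cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{theoremx}{Theorem}
\renewcommand{\thetheoremx}{\Alph{theoremx}}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{setup}[theorem]{Setup}
\newtheorem{notation}[theorem]{Notation}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathcal{R}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\DD}{\mathbb{D}}
\newcommand{\BB}{\mathbb{B}}
\newcommand{\ZZ}{\mathbb{Z}}
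\newcommand{\g}{\mathfrak{g}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\fq}{\mathfrak{q}}
\newcommand{\aff}{\mathrm{aff}}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\Kos}{Kos}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\depth}{depth}
\DeclareMathOperator{\reg}{reg}
\DeclareMathOperator{\Ht}{ht}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\diag}{diag}

\begin{document}

\title[Blowup algebras of commutator ideals]{Blowup algebras of commutator ideals in arbitrary characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $J$ be the ideal generated by the entries of the commutator of two generic $n\times n$ matrices over a field. For every $n$ and in every characteristic, we prove that $J$ is of linear type, that its Rees algebra is a normal Cohen--Macaulay domain, and that its associated graded algebra is a normal Gorenstein domain. In particular, the symbolic and ordinary powers of $J$ coincide. We find the stable depth of these powers, bound their regularity, and show that their Hilbert functions do not depend on the field. The proofs rest on the Cohen--Macaulayness of the Koszul homology of $J$. We derive it from the Frobenius splitting of the cotangent bundle of a flag variety, by means of positive braids and a degeneration of matrices of twice the size.
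\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Let $I$ be an ideal of a Noetherian ring. Its powers are encoded in the Rees algebra $\R(I)=\bigoplus_{m\geq 0} I^mT^m$ and in the associated graded algebra $\gr(I)=\bigoplus_{m\geq 0} I^m/I^{m+1}$. The symbolic powers $I^{(m)}$ give rise in the same way to algebras $\R^s(I)$ and $\gr^s(I)$. The basic problems about these blowup algebras are to compare the ordinary ones with the symbolic ones, and to understand their singularities and their equations.

De Stefani, Monta\~no, and N\'u\~nez-Betancourt studied these problems for determinantal ideals using Frobenius splittings \cite{DMN}. Among their examples is the \emph{commutator ideal}
\[
J=I_1(XY-YX)\subseteq R=K[X,Y],
\]
where $X$ and $Y$ are generic $n\times n$ matrices. Through a computation of Kadyrsizova \cite{Kad}, their method applies to $J$ for $n\leq 3$ \cite[Example 5.16]{DMN}. For general $n$, even the first power is difficult: that $R/J$ is reduced and Cohen--Macaulay is a conjecture of Artin and Hochster from 1982. Our main result describes all the powers of $J$, for all $n$ and over all fields.

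\begin{theoremx}\label{ThmA}
Let $K$ be a field and $n\geq 2$. Then the following hold (Theorem \ref{ThmBlowup}).
\begin{enumerate}
\item $J$ is of linear type, that is, $\Sym(J)\cong\R(J)$.
\item $\R(J)$ is a normal Cohen--Macaulay domain.
\item $\gr(J)$ is a normal Gorenstein domain.
\item $J$ is prime and $J^{(m)}=J^m$ for every $m$. Thus $\R^s(J)=\R(J)$ and $\gr^s(J)=\gr(J)$.
\end{enumerate}
\end{theoremx}

The irreducibility of $V(J)$ is due to Motzkin and Taussky \cite{MT} and to Gerstenhaber \cite{Ger}. In characteristic zero, Ginzburg showed that its normalization is Cohen--Macaulay \cite{Gin}. Recently, Sempliner and Yang proved that the commuting schemes of reductive groups and of their Lie algebras are normal and Cohen--Macaulay, under suitable hypotheses on the characteristic \cite{SY}; see also the preprints \cite{Cha,SXY}. These results concern the commuting scheme itself, that is, the part of $\gr(J)$ of degree zero. We claim no priority for that part, although our argument does not use these works and gives an independent proof of it. We are not aware of an earlier treatment in the literature of the higher powers of $J$ for general $n$, in any characteristic.

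We also obtain the following numerical information.

\begin{theoremx}\label{ThmB}
Let $K$ be a field, $n\geq 2$, and $m\geq 1$.
\begin{enumerate}
\item $\depth(R/J^{(m)})\geq \max\{n^2+n-m+1,\,n^2+1\}$, and $\depth(R/J^{(m)})=n^2+1$ for $m\gg0$ (Theorem \ref{ThmNum}).
\item $2m-1\leq\reg(R/J^{(m)})\leq 2m-2+n^2-n$ (Theorem \ref{ThmNum}).
\item $\R(J)$ is defined over $R$ by linear forms with coefficients of degree at most $n^2-n$ (Theorem \ref{ThmNum}).
\item The Hilbert function of $R/J^{(m)}$ is independent of $K$ (Theorem \ref{ThmZ}).
\end{enumerate}
\end{theoremx}

Theorems \ref{ThmA} and \ref{ThmB} are obtained from the approximation complexes of Herzog, Simis, and Vasconcelos \cite{HSV}. To apply that theory we need a bound for the local number of generators of $J$ (Section \ref{SecPowers}), and the following result, whose proof takes up most of the paper.

\begin{theoremx}\label{ThmC}
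Over any field, every nonzero Koszul homology module of the entries of $XY-YX$ is Cohen--Macaulay of dimension $n^2+n$ (Theorem \ref{ThmSCM}).
\end{theoremx}

We make no claim that $J$ is compatibly split for general $n$. Frobenius enters instead through the vanishing theorem of Kumar, Lauritzen, and Thomsen for cotangent bundles of flag varieties \cite{KLT}. We combine it with the affine braid group action of Bezrukavnikov and Riche \cite{BR,Ric} to show that certain braids are represented by Cohen--Macaulay sheaves on the Steinberg scheme (Section \ref{SecBraids}). These sheaves filter the homology of a Koszul complex (Section \ref{SecSteinberg}), which is a degeneration of the Koszul complex of the commutator. The degeneration only controls points that can be moved to its special fiber. We overcome this by showing that the origin for $n\times n$ matrices is seen at such a point for $2n\times 2n$ matrices (Section \ref{SecComm}).

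Several ingredients have precedents. The idea of studying commuting matrices through a Gr\"obner degeneration to equations involving triangular matrices is Knutson's \cite{Knu}; the family used here is modeled on the wonderful compactification. The use of positive braids to bound cohomology follows Bezrukavnikov and Mirkovi\'c \cite{BM}. For reduced positive braids, Cohen--Macaulayness was proved in \cite{BR} in characteristic zero or larger than the Coxeter number. Our filtration is a coherent analogue of the partial traces and Jucys--Murphy filtrations of link homology \cite{GHMN,BT}.

\section{Notation and preliminaries}

From here to the end of Section \ref{SecSteinberg}, varieties are defined over an algebraically closed field $K$ of any characteristic.

\subsection{Koszul homology and blowup algebras}
We write $\Kos(\mathbf f)$ for the Koszul complex on a sequence $\mathbf f$, or on the entries of a matrix. Up to isomorphism it is unchanged by an invertible linear transformation of the sequence. We write $\mu(-)$ for the minimal number of generators.

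\begin{theorem}[{\cite[Theorem 2.6]{HSV}, see also \cite{HSV2}}]\label{ThmHSV}
Let $A$ be a Gorenstein local ring and $I=(f_1,\dots,f_r)$ an ideal of positive height. Suppose that the homology modules $H_i$ of $\Kos(f_1,\dots,f_r)$ are zero or Cohen--Macaulay, and that $\mu(I_\fp)\leq\Ht(\fp)$ for all primes $\fp\supseteq I$. Then $I$ is of linear type, $\R(I)$ is Cohen--Macaulay, and $\gr(I)$ is Gorenstein. Moreover, with $S_j=\Sym^j(A^r)$, the approximation complexes
\begin{equation}\label{EqApprox}
0\to H_m\otimes S_0\to\dots\to H_1\otimes S_{m-1}\to H_0\otimes S_m\to I^m/I^{m+1}\to 0
\end{equation}
are exact.
\end{theorem}

\begin{remark}\label{RemRank}
Let $\Phi$ be a square matrix of rank $r$ over a domain $A$, and suppose that one of its $r$-minors is a unit. Let $\xi$ be a column of variables. Row and column operations turn $\Phi\xi$ into $(\xi_1,\dots,\xi_r,0,\dots,0)$. Hence the homology of $\Kos(\Phi\xi)$ over $A[\xi]$ is free over $A$.
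\end{remark}

\begin{remark}\label{RemPull}
Let $f\colon M'\to M$ be a morphism of smooth varieties, and $Q\subseteq M$ a local complete intersection of pure codimension $c$. If $f^{-1}(Q)$ has codimension at least $c$, then local equations of $Q$ pull back to a regular sequence. So $f^{-1}(Q)$ is a local complete intersection, and $Lf^*\cO_Q=\cO_{f^{-1}(Q)}$.
\end{remark}

\subsection{Complexes with Cohen--Macaulay homology}
A coherent sheaf is \emph{Cohen--Macaulay of dimension $e$} if this holds for each of its nonzero stalks at closed points. We allow the zero sheaf and the zero module.

\begin{lemma}\label{LemDeform}
Let $A$ be a Noetherian local domain, $z\neq0$ an element of its maximal ideal, and $C$ a bounded complex of finite free modules. Suppose that every $H_i(C/zC)$ is Cohen--Macaulay of dimension $e$, and that $z$ is a nonzerodivisor on $H_\bullet(C)_\fq$ for each prime $\fq\ni z$ with $\dim(A/\fq)=e$. Then $z$ is a nonzerodivisor on every $H_i(C)$, and $H_i(C)$ is Cohen--Macaulay of dimension $e+1$.
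\end{lemma}
\begin{proof}
Let $M\subseteq H_i(C)$ be the submodule of elements killed by a power of $z$. There are injections $M/zM\hookrightarrow H_i(C)/zH_i(C)\hookrightarrow H_i(C/zC)$. So any associated prime $\fq$ of $M/zM$ contains $z$ and has $\dim(A/\fq)=e$. Since $M_\fq=0$ for such primes, $M=0$ by Nakayama's lemma. This holds for all $i$, so the long exact sequence gives $H_i(C)/zH_i(C)\cong H_i(C/zC)$.
\end{proof}

\begin{lemma}\label{LemExt}
Let $Z$ be an irreducible closed subset of dimension $e$ of a variety, with generic point $\zeta$. Let $\cG_1,\dots,\cG_r$ be Cohen--Macaulay sheaves of dimension $e$ supported on $Z$, each of length one at $\zeta$. Let $C$ be an iterated extension of shifts of $\cG_1,\dots,\cG_r$ in the derived category, each used once. If $H_\bullet(C)_\zeta$ has total length $r$, then every $H_i(C)$ is Cohen--Macaulay of dimension $e$.
\end{lemma}
\begin{proof}
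We use induction on $r$, the case $r=1$ being clear. Take a triangle $C'\to C\to C''$ whose outer terms are built from $r'$ and $r''$ of the sheaves, with $r'+r''=r$ and $r',r''>0$. Their homologies have total length at most $r'$ and $r''$ at $\zeta$. The hypothesis forces both bounds to be attained, and the connecting maps $H_{i+1}(C'')\to H_i(C')$ to vanish at $\zeta$. By induction, the homology sheaves of $C'$ and $C''$ are Cohen--Macaulay of dimension $e$. In particular they have no associated point other than $\zeta$, so the connecting maps are zero. Thus $H_i(C)$ is an extension of $H_i(C'')$ by $H_i(C')$.
\end{proof}

\subsection{Matrices with invariant flags}

\begin{setup}\label{SetupFlag}
Let $N\geq2$, let $\g$ be the space of $N\times N$ matrices, and set $d=N^2$. For $1\leq k\leq N$, let $\cY_k$ be the variety of pairs formed by $x\in\g$ and an $x$-stable partial flag $F_k\subset F_{k+1}\subset\dots\subset F_N=K^N$, with $\dim F_j=j$. It has the form $\GL_N\times^P\mathrm{Lie}(P)$, so it is smooth of dimension $d$ with trivial canonical bundle.

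Put $\cY=\cY_1$, and let $t_i$ be the function on $\cY$ given by the eigenvalue of $x$ on $F_i/F_{i-1}$. On $\cY\times\cY$ we mark the data of the second factor with a prime. Set
\[
\cS_k=\cY\times_{\cY_k}\cY\subseteq\cY\times\cY.
\]
Thus $\cS_1$ is the diagonal $\Delta$, and $\cS_N=\{x=x'\}$ is the Steinberg scheme.
\end{setup}

\begin{remark}\label{RemDim}
The locus in $\cS_N$ where $F$ and $F'$ have a given relative position is a vector bundle of total dimension $d$ over an orbit of pairs of flags. The $t_i$ are independent linear forms on its fibers. Hence $\cS_N$ has dimension $d$, and the locus where $x$ has a repeated eigenvalue has dimension at most $d-1$. The same bounds hold for $\cY_k\times_\g\cY$, which is an image of $\cS_N$.

By Remark \ref{RemPull}, applied to the diagonal of $\cY_k$, the scheme $\cS_k$ is a local complete intersection of dimension $d$. Its normal bundle is pulled back from the tangent bundle of $\cY_k$, so $\omega_{\cS_k}\cong\cO_{\cS_k}$.
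\end{remark}

A \emph{kernel} is an object of $D^b\mathrm{Coh}(\cY\times\cY)$ whose homology is supported on $\cS_N$. A kernel $\cF$ defines the functor $Rp_{1*}(\cF\otimes^Lp_2^*-)$ on $D^b\mathrm{Coh}(\cY)$. Composition of functors corresponds to the convolution
\[
\cF*\cG=Rp_{13*}(p_{12}^*\cF\otimes^Lp_{23}^*\cG).
\]
Let $\DD=R\mathcal{H}om(-,\cO_{\cY\times\cY})[d]$. The projections of $\cS_N$ to $\cY$ are proper and $\omega_\cY$ is trivial, so Grothendieck duality gives
\begin{equation}\label{EqDual}
\DD(\cF*\cG)\cong\DD\cF*\DD\cG.
\end{equation}
We write $D^{\leq0}$ and $D^{\geq0}$ for the complexes with cohomology in nonpositive and nonnegative cohomological degrees, respectively.

\section{Cohen--Macaulay kernels and positive braids}\label{SecBraids}

In this section we work in Setup \ref{SetupFlag}. The goal is Theorem \ref{ThmKernels}, which supplies the sheaves to which Lemma \ref{LemExt} will be applied.

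\subsection{The elementary kernels}
For $1\leq i<N$, define $Z_i\subseteq\cS_N$ by the conditions
\[
F_j=F_j'\quad(j\neq i),\qquad (x-t_i)F_{i+1}\subseteq F_i'.
\]
This is a vector bundle over the variety of such pairs of flags, so it is smooth and irreducible. On $Z_i$, the sequence $t'$ is obtained from $t$ by the transposition $s_i=(i\;\;i+1)$. The variety $Z_i$ is stable under exchanging the two factors, and the equality $F_i=F_i'$ defines a divisor on it, which we also denote by $\Delta$. Set
\[
\cT_i^+=\cO_{Z_i},\qquad \cT_i^-=\cO_{Z_i}(-\Delta).
\]

\begin{lemma}\label{LemElem}
\begin{enumerate}
\item For either projection $p\colon Z_i\to\cY$ we have $Rp_*\cO_{Z_i}=\cO_\cY$.
\item There are exact sequences
\[
0\to\cO_\Delta\to\cO_{Z_i\cup\Delta}\to\cT_i^+\to0,\qquad
0\to\cT_i^-\to\cO_{Z_i\cup\Delta}\to\cO_\Delta\to0.
\]
\item $\DD\cT_i^{\pm}\cong\cT_i^{\mp}$.
\end{enumerate}
\end{lemma}
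\begin{proof}
On $\cY$ put $E=F_{i+1}/F_{i-1}$ and $l=F_i/F_{i-1}$. Let $P\to\cY$ be the bundle of lines $l'\subset E$. Then $Z_i$ is the divisor in $P$ cut out by the section $x-t_i$ of $\Hom(E/l,E/l')$. This bundle has degree one on the fibers, which gives (1).

The diagonal is the divisor in $P$ cut out by the natural section of $\Hom(l',E/l)$. The intersection $Z_i\cap\Delta$ is the principal divisor $t_i=t_{i+1}$ of $\Delta$. So the sequences in (2) are the two usual sequences for a sum of two divisors. Finally, $\omega_P=\Hom(E/l',l')$, and adjunction gives $\omega_{Z_i}=\Hom(E/l,l')=\cO_{Z_i}(-\Delta)$. This proves (3).
\end{proof}

\subsection{Positive affine braids}
Let $W$ and $\Lambda$ be the Weyl group and the weight lattice of $\SL_N$, and let $w_0\in W$ be the longest element. Let $W_\aff=W\ltimes\Lambda$, with translations $\tau_\lambda$ and length function $\ell$. The extended affine braid group $\BB_\aff$ has generators $T_y$ for $y\in W_\aff$, with $T_yT_{y'}=T_{yy'}$ whenever the lengths add. The elements $T_i=T_{s_i}$, $1\leq i<N$, generate the finite braid group $\BB$. There are commuting elements $\theta_\lambda$ for $\lambda\in\Lambda$, with $\theta_\lambda=T_{\tau_\lambda}$ if $\lambda$ is dominant. We refer to \cite[\S1.1]{BR} and \cite[\S1.1]{Ric} for these facts.

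An element of $\BB_\aff$ is \emph{positive} if it is a product of elements $T_y$. Line bundles $\cO(\lambda)$ on $\cY$ are pulled back from the flag variety, with dominant weights giving globally generated bundles.

\begin{theorem}[{\cite[Theorem 1.6.1 and Lemma 1.5.1]{BR}}]\label{ThmBR}
In any characteristic, $\BB_\aff$ acts on $D^b\mathrm{Coh}(\cY)$, up to isomorphism of functors, in such a way that $T_i^{\pm1}$ acts by the kernel $\cT_i^\pm$ and $\theta_\lambda$ acts by tensoring with $\cO(\lambda)$.
\end{theorem}

The theorem is stated in \cite{BR} for matrices modulo scalars. Our $\cY$ is the product of that variety with $\mathbb A^1$, via the coordinate $x_{11}$, and our kernels are the external products of theirs with the diagonal of $\mathbb A^1$. The inverse kernel is written there as $\cO_{Z_i}(-\rho,\rho-\alpha_i)$. This is $\cT_i^-$: on the $\mathbb P^1\times\mathbb P^1$-bundle of pairs of flags, both line bundles have bidegree $(-1,-1)$ and restrict to $\cO(-\alpha_i)$ on the diagonal.

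We also need that
\begin{equation}\label{EqKLT}
H^j(\cY,\cO(\lambda))=0\quad\text{for $j>0$ and $\lambda$ dominant.}
\end{equation}
For the cotangent bundle of the flag variety in place of $\cY$, this is proved in \cite{Bro} in characteristic zero and in \cite{KLT} in good characteristic; see also \cite[Theorem 5.2.1]{BK}. Every prime is good for $\SL_N$. As a vector bundle over the flag variety, $\cY$ is an extension of a trivial bundle by the cotangent bundle. Filtering the symmetric powers of its dual gives \eqref{EqKLT}.

\begin{proposition}\label{PropPositive}
If $b\in\BB_\aff$ is positive, then $R\Gamma(\cY,b\cdot\cO_\cY)\in D^{\leq0}$.
\end{proposition}
\begin{proof}
Write $b=T_{r_1}\cdots T_{r_m}T_\omega$, where the $r_j$ are simple affine reflections and $\ell(\omega)=0$. We use induction on $m$.

Suppose first that $r_1\cdots r_m$ is reduced, so that $b=T_y$ for some $y$. Choose $\lambda$ dominant with $y\in W\tau_\lambda W$. Every element of this double coset can be written as $uy_0v$ with $u,v\in W$ and with lengths adding, where $y_0$ is its shortest element. Hence $b\in\BB\,\theta_\lambda\,\BB$. By Lemma \ref{LemElem}(1) and the projection formula, $T_i\cdot\cO_\cY\cong\cO_\cY$ and $R\Gamma\circ T_i\cong R\Gamma$. The same then holds for all elements of $\BB$. Therefore $R\Gamma(b\cdot\cO_\cY)\cong R\Gamma(\cO(\lambda))$, and \eqref{EqKLT} applies.

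Otherwise, take the first $j$ for which $r_1\cdots r_j$ is not reduced, and put $r=r_j$. Then $r_1\cdots r_{j-1}$ has a reduced expression ending in $r$. So $b=b'T_r^2b''$, where $b'$ and $b''$ are positive and involve $m-2$ reflections altogether. For any object $M$ there are an object $M'$ and triangles
\[
M\to M'\to T_rM,\qquad T_rM\to M'\to T_r^2M.
\]
For $r=s_i$, these are obtained by letting the sequences of Lemma \ref{LemElem}(2) act on $M$ and then applying $T_i$. The remaining simple affine reflection is conjugate to $s_1$ by an element of length zero, so the triangles exist for it as well. Take $M=b''\cdot\cO_\cY$ and apply $R\Gamma\circ b'$. By induction, the images of $M$ and $T_rM$ lie in $D^{\leq0}$. The first triangle gives the same for $M'$, and then the second gives it for $T_r^2M$.
\end{proof}

\subsection{A family of Cohen--Macaulay kernels}

\begin{notation}
For $2\leq k\leq N$ and a sequence of signs $\epsilon=(\epsilon_2,\dots,\epsilon_N)$, set
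\[
\cC_k^\pm=\cT_{k-1}^\pm*\dots*\cT_1^\pm,\qquad
\cT_\epsilon=\cC_2^{\epsilon_2}*\dots*\cC_N^{\epsilon_N}.
\]
Over the matrices with distinct eigenvalues, $\cY\to\g$ is an \'etale $W$-cover. Let $Z\subseteq\cS_N$ be the closure of the graph of $w_0$, and let $\zeta$ be its generic point.
\end{notation}

\begin{theorem}\label{ThmKernels}
Each $\cT_\epsilon$ is a Cohen--Macaulay sheaf of dimension $d$, supported on $Z$ and of length one at $\zeta$.
\end{theorem}
\begin{proof}
Put $c_k^\pm=T_{k-1}^{\pm1}\cdots T_1^{\pm1}$ and $\beta=c_2^{\epsilon_2}\cdots c_N^{\epsilon_N}$. Define $\gamma_1=1$ and $\gamma_k=T_1\cdots T_{k-1}\gamma_{k-1}$, so that $\gamma_N=T_{w_0}$. The braid $L_k=T_{k-1}\cdots T_1T_1\cdots T_{k-1}$ commutes with $T_1,\dots,T_{k-2}$. Hence
\[
c_k^-\gamma_k=\gamma_{k-1},\qquad c_k^+\gamma_k=\gamma_{k-1}L_k.
\]
It follows that $\beta T_{w_0}$ is a product of some of the $L_k$, so it is positive. Conjugation by $T_{w_0}$ permutes the $T_i$, so $T_{w_0}\beta$ is positive too.

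Let $\lambda$ be strictly dominant. By the Iwahori--Matsumoto length formula, one of $\tau_\lambda w_0$ and $w_0\tau_\lambda$ has length $\ell(\tau_\lambda)-\ell(w_0)$. So one of $\theta_\lambda T_{w_0}^{-1}$ and $T_{w_0}^{-1}\theta_\lambda$ is positive. In either case $\theta_\lambda\beta\theta_\lambda$ is positive, and Proposition \ref{PropPositive} gives
\[
R\Gamma\big(\cY\times\cY,\cT_\epsilon\otimes\cO(\lambda,\lambda)\big)\cong R\Gamma(\cY,\theta_\lambda\beta\theta_\lambda\cdot\cO_\cY)\in D^{\leq0}.
\]
The variety $\cY\times\cY$ is projective over $\g\times\g$, and $\cO(\lambda,\lambda)$ is ample. Replacing $\lambda$ by a large multiple and using Serre's theorems, we obtain $\cT_\epsilon\in D^{\leq0}$ for every $\epsilon$.

By \eqref{EqDual} and Lemma \ref{LemElem}(3), $\cT_\epsilon\cong\DD\cT_{-\epsilon}$. Since $\cS_N$ has codimension $d$, the functor $\DD$ takes kernels in $D^{\leq0}$ to $D^{\geq0}$. Thus $\cT_\epsilon$ and $\DD\cT_\epsilon$ are both sheaves, which means that $\cT_\epsilon$ is Cohen--Macaulay of dimension $d$.

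Over the matrices with distinct eigenvalues, $\cT_i^\pm$ is the structure sheaf of the graph of $s_i$. The image of $\beta$ in $W$ is $w_0$, so there $\cT_\epsilon$ is the structure sheaf of the graph of $w_0$. By Remark \ref{RemDim}, no component of its support lies over the remaining matrices.
\end{proof}

\section{Koszul homology on the Steinberg scheme}\label{SecSteinberg}

We keep Setup \ref{SetupFlag}, and study the kernels
\[
\cK_k=\Kos(t_1-t_k',\,t_2-t_{k-1}',\,\dots,\,t_k-t_1')\otimes\cO_{\cS_k},\qquad 1\leq k\leq N.
\]
We first treat the last element of the sequence.

\begin{proposition}\label{PropStep}
For $2\leq k\leq N$, multiplication by $t_k-t_1'$ on $\cO_{\cS_k}$ has cokernel $\cO_{\cS_{k-1}}*\cC_k^+$ and kernel $\cO_{\cS_{k-1}}*\cC_k^-$.
\end{proposition}
\begin{proof}
For $1\leq j\leq k$, let $P_j\to\cY$ be the $\mathbb P^{k-j}$-bundle whose fiber over $(x,F')$ consists of the hyperplanes $H\subset F_k'$ that contain $F_{j-1}'$. Define $Q_j\subseteq P_j$ by the condition
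\[
(x-t_j')F_k'\subseteq H.
\]
On $Q_j$ the hyperplane $H$ is $x$-stable. Using the partial flag $H\subset F_k'\subset\dots\subset F_N'$, we regard $Q_j$ as a closed subscheme of $\cY_{k-1}\times_\g\cY$.

Locally, choose a basis $e_1,\dots,e_k$ adapted to $F'$, write $H=\ker(\eta)$, and put $y=x-t_j'$. Since $yF_j'\subseteq F_{j-1}'$, the equations of $Q_j$ in $P_j$ are
\begin{equation}\label{EqQ}
\eta(ye_{j+1})=\dots=\eta(ye_k)=0.
\end{equation}
By Remark \ref{RemDim} we have $\dim Q_j\leq d$. So these equations form a regular sequence, and $Q_j$ is a local complete intersection of dimension $d$.

Convolution on the right with $\cT_j^+$ is the functor $R(1\times p_2)_*L(1\times p_1)^*$, where $p_1,p_2\colon Z_j\to\cY$ are the projections. This formula also makes sense on $\cY_{k-1}\times\cY$. We claim that
\begin{equation}\label{EqClaim}
\cO_{Q_{j+1}}*\cT_j^+\cong\cO_{Q_j}\qquad(1\leq j<k).
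\end{equation}

Let $\Gamma=(1\times p_1)^{-1}(Q_{j+1})$. A point of $\Gamma$ consists of a point $(x,F',H)$ of $P_j$ and a flag $F''$ that agrees with $F'$ except possibly in position $j$. Write
\[
F_j''=F_{j-1}'+\langle ue_j+ve_{j+1}\rangle,\qquad ye_{j+1}\equiv be_j+ce_{j+1}\pmod{F_{j-1}'}.
\]
On $Z_j$, the eigenvalue of $x$ on $F_{j+1}''/F_j''$ is $t_j'$. Therefore $\Gamma$ is locally defined in $\mathbb P^1\times P_j$ by
\begin{equation}\label{EqGamma}
cu-bv=0,\qquad \eta(e_j)u+\eta(e_{j+1})v=0,\qquad \eta(ye_{j+2})=\dots=\eta(ye_k)=0.
\end{equation}
Here the first equation defines $Z_j$, the second says that $F_j''\subseteq H$, and the others are the equations \eqref{EqQ} for $Q_{j+1}$. The determinant of the two linear forms in $u,v$ is $\eta(ye_{j+1})$, so $\Gamma$ maps to $Q_j$. A fiber can have dimension one only if $c=t_{j+1}'-t_j'$ vanishes. By Remark \ref{RemDim}, $\dim\Gamma\leq d$.

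It follows that \eqref{EqGamma} is a regular sequence, and that $L(1\times p_1)^*\cO_{Q_{j+1}}=\cO_\Gamma$ by Remark \ref{RemPull}. The derived direct image of the Koszul complex $\cO(-2)\to\cO(-1)^2\to\cO$ of two linear forms on $\mathbb P^1$ is the Koszul complex of their determinant. So the derived direct image of $\cO_\Gamma$ is locally the Koszul complex of \eqref{EqQ}. In other words, the natural map $\cO_{Q_j}\to R(1\times p_2)_*\cO_\Gamma$ is an isomorphism. This proves \eqref{EqClaim}.

Iterating gives $\cO_{Q_1}\cong\cO_{Q_k}*\cC_k^+$. Now pull back along $\cY\times\cY\to\cY_{k-1}\times\cY$. This commutes with convolution on the right, because the two operations involve different factors. The inverse image of $Q_k$ is $\cS_{k-1}$, and that of $Q_1$ is the subscheme $Q\subseteq\cS_k$ defined by $t_k=t_1'$. By Remark \ref{RemPull}, $Q$ is a local complete intersection of dimension $d$, and
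\[
\cO_Q\cong\cO_{\cS_{k-1}}*\cC_k^+.
\]
Since $\omega_{\cS_k}$ is trivial, the kernel of $t_k-t_1'$ is $\mathcal{H}om(\cO_Q,\cO_{\cS_k})\cong\DD\cO_Q$. By \eqref{EqDual}, Remark \ref{RemDim}, and Lemma \ref{LemElem}(3), this is $\cO_{\cS_{k-1}}*\cC_k^-$.
\end{proof}

\begin{theorem}\label{ThmSteinberg}
Every homology sheaf of $\cK_N$ is Cohen--Macaulay of dimension $d$.
\end{theorem}
\begin{proof}
Let $\cF$ be a kernel and $\mathbf f(t,t')$ a sequence of polynomials. The sheaves $\cT_i^\pm$ are line bundles on $Z_i$, where the two sequences of eigenvalues differ by $s_i$. So the projection formula on $\cY\times Z_i$ gives
\[
\Kos(\mathbf f(t,t'))\otimes(\cF*\cT_i^\pm)\cong\big(\Kos(\mathbf f(t,s_it'))\otimes\cF\big)*\cT_i^\pm.
\]
Moving a Koszul complex past $\cC_k^\pm$ in this way replaces $t_{j+1}'$ by $t_j'$ for $1\leq j<k$. By Proposition \ref{PropStep} there is a triangle
\[
\cO_{\cS_{k-1}}*\cC_k^-[1]\to\Kos(t_k-t_1')\otimes\cO_{\cS_k}\to\cO_{\cS_{k-1}}*\cC_k^+.
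\]
Tensoring it with $\Kos(t_1-t_k',\dots,t_{k-1}-t_2')$, we obtain a triangle
\[
\cK_{k-1}*\cC_k^-[1]\to\cK_k\to\cK_{k-1}*\cC_k^+.
\]
Since $\cK_1=\cO_\Delta\oplus\cO_\Delta[1]$, the complex $\cK_N$ is an iterated extension of $2^N$ shifts of sheaves of the form $\cT_\epsilon$.

Near $\zeta$, the scheme $\cS_N$ is reduced and equal to $Z$, and all the functions $t_i-t_{N+1-i}'$ vanish on it. So the homology of $\cK_N$ has total length $2^N$ at $\zeta$. Theorem \ref{ThmKernels} and Lemma \ref{LemExt} finish the proof.
\end{proof}

\section{Koszul homology of the commutator ideal}\label{SecComm}

In this section we prove Theorem \ref{ThmC}. The next setup is used for the rest of the paper.

\begin{setup}\label{SetupComm}
Let $K$ be a field, $n\geq2$, and $X,Y$ generic $n\times n$ matrices. Let $R=K[X,Y]$ with the standard grading, $J=I_1([X,Y])$, and $H_i=H_i(\Kos([X,Y]))$. The depth of a graded module is taken at the homogeneous maximal ideal.
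\end{setup}

\subsection{A degeneration of the commutator}
Suppose that $K$ is algebraically closed, and take $N=2n$ in Setup \ref{SetupFlag}. Put $a_i=2i-N-1$ for $1\leq i\leq N$. On $M=\GL_N\times\g\times\mathbb A^1$, with coordinates $(h,\xi,z)$, define matrices $U$ and $L$ and a complex $C$ by
\[
U_{ij}=z^{\max(a_i-a_j,0)}\xi_{ij},\qquad L_{ij}=z^{\max(a_j-a_i,0)}\xi_{ij},\qquad C=\Kos(hU-Lh).
\]
For $z=0$, the matrices $U$ and $L$ are upper and lower triangular, respectively, and they have the same diagonal. For $z\neq0$, put $D=\diag(z^{a_1},\dots,z^{a_N})$. Then $L=D^{-1}UD$, and so
\begin{equation}\label{EqGeneric}
hU-Lh=D^{-1}[Dh,U].
\end{equation}
Thus, in the coordinates $(Dh,U,z)$ on the open set $z\neq0$, the complex $C$ is the Koszul complex of the commutator of two $N\times N$ matrices.

\begin{proposition}\label{PropFamily}
The homology sheaves of $C$ have projective dimension at most $N^2-N$ on an open neighborhood of the divisor $z=0$.
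\end{proposition}
\begin{proof}
Let $\mathfrak b^+$ and $\mathfrak b^-$ be the spaces of upper and lower triangular matrices, and let $F^+$ and $F^-$ be the flags that they preserve. Consider the smooth morphism
\begin{align*}
\GL_N\times\GL_N\times\mathfrak b^+\times\mathfrak b^-&\longrightarrow\cY\times\cY,\\
(g,h,U,L)&\longmapsto\big((gUg^{-1},gF^+),\,(gh^{-1}Lhg^{-1},gh^{-1}F^-)\big),
\end{align*}
which has relative dimension $N^2+N$. It pulls $x-x'$ back to $gh^{-1}(hU-Lh)g^{-1}$, and $t_i-t_{N+1-i}'$ back to $U_{ii}-L_{ii}$. The complex $\Kos(x-x')$ resolves $\cO_{\cS_N}$ by Remark \ref{RemDim}. So the pullback of $\cK_N$ is quasi-isomorphic to $K[\GL_N]\otimes_K(C/zC)$. By Theorem \ref{ThmSteinberg}, the homology of $C/zC$ is Cohen--Macaulay of dimension $N^2+N$.

We now check the other hypothesis of Lemma \ref{LemDeform}. The entries of $hU-Lh$ have the form $\Phi(h,z)\xi$ for a square matrix $\Phi$ of size $N^2$. By \eqref{EqGeneric}, $\Phi$ has generic rank $N^2-N$. Let $z=0$, and write $h=b_-wb_+$, with $b_\pm\in\mathfrak b^\pm$ invertible and $w$ a permutation matrix. Conjugation by $b_\pm$ preserves $\mathfrak b^\pm$ and the diagonals of its elements. Hence
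\[
\dim\ker\Phi(h,0)=\dim\ker\Phi(w,0)=\ell(w)+\mathrm{cyc}(w),
\]
where $\mathrm{cyc}(w)$ is the number of cycles of $w$. The cell of such $h$ has codimension $\ell(w)$ in $\GL_N$. So the part of the support of $H_\bullet(C/zC)$ that lies over this cell has dimension $N^2+\mathrm{cyc}(w)$. This equals $N^2+N$ only for $w=1$. Over that cell $\Phi$ has rank $N^2-N$, and so $z$ is a nonzerodivisor on the homology of $C$ there, by Remark \ref{RemRank}.

By Lemma \ref{LemDeform}, the homology of $C$ is Cohen--Macaulay of dimension $N^2+N+1$ at the closed points with $z=0$. As $\dim M=2N^2+1$, its projective dimension at these points is at most $N^2-N$. This is an open condition.
\end{proof}

\subsection{Passing to matrices of half the size}

\begin{theorem}\label{ThmSCM}
In Setup \ref{SetupComm}, every nonzero $H_i$ is Cohen--Macaulay of dimension $n^2+n$.
\end{theorem}
\begin{proof}
We may suppose that $K$ is algebraically closed. Since $\dim(R/J)=n^2+n$ \cite{MT,Ger}, it suffices to show that $\depth(H_i)\geq n^2+n$ whenever $H_i\neq0$.

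Fix distinct $\alpha,\beta\in K^\times$. For $1\leq j\leq n$, the matrix $D$ acts on the plane $\langle e_j,e_{N+1-j}\rangle$ as $\diag(z^{-k},z^k)$, where $k=N+1-2j>0$. Define $h(z)$ on this plane by
\[
h(z)=\begin{pmatrix}(\alpha+\beta)z^k&-\alpha\beta\\1&0\end{pmatrix},
\quad\text{so that}\quad
Dh(z)=\begin{pmatrix}\alpha+\beta&-\alpha\beta z^{-k}\\z^k&0\end{pmatrix}.
\]
The matrix $h(z)$ is invertible for all $z$, including $z=0$. For $z\neq0$, the matrix $Dh(z)$ is conjugate to $A_0=\diag(\alpha I_n,\beta I_n)$. The open set of Proposition \ref{PropFamily} contains the point $(h(0),0,0)$, and hence it contains $(h(z),0,z)$ for some $z\neq0$. By \eqref{EqGeneric} and conjugation, the Koszul homology of the commutator on $\g\times\g$ has projective dimension at most $N^2-N$ at $(A_0,0)$.

Let $\mathfrak l\subseteq\g$ be the space of matrices $A=\diag(A_1,A_2)$ with blocks of size $n$. Since $\mathfrak l+[\g,A_0]=\g$, the morphism
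\[
\GL_N\times\mathfrak l\times\g\to\g\times\g,\qquad(g,A,B)\mapsto(gAg^{-1},gBg^{-1})
\]
is smooth at $q=(1,A_0,0)$. Its source has dimension $2N^2+2n^2$. By the Auslander--Buchsbaum formula, the homology of $\Kos([A,B])$ on the source has depth at least $N^2+2n^2+2n$ at $q$.

The four blocks of $[A,B]$ are
\[
[A_1,B_{11}],\qquad[A_2,B_{22}],\qquad A_1B_{12}-B_{12}A_2,\qquad A_2B_{21}-B_{21}A_1.
\]
Near $q$, the entries of the last two are invertible linear transformations of the entries of $B_{12}$ and $B_{21}$. So near $q$ the total homology of $\Kos([A,B])$ is
\[
\bigoplus_{i,j}K[\GL_N]\otimes_KH_i\otimes_KH_j.
\]
Adding a scalar matrix to $X$ does not change $[X,Y]$. Hence $H_i$ has the same depth at $(\alpha I_n,0)$ and at $(\beta I_n,0)$ as at the origin. Depth is additive for tensor products over $K$, so the summand with $j=i$ gives
\[
N^2+2\depth(H_i)\geq N^2+2n^2+2n.\qedhere
\]
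\end{proof}

\section{Symbolic and ordinary powers of the commutator ideal}\label{SecPowers}

We now prove Theorems \ref{ThmA} and \ref{ThmB}.

\subsection{Local numbers of generators}
In this subsection $K$ is algebraically closed. For a commuting pair $(A,B)$ of $n\times n$ matrices, let $\delta(A,B)$ be the largest degree of the minimal polynomial of a linear combination $aA+bB$. The set $V_e\subseteq V(J)$ where $\delta\leq e$ is closed. It is stable under the action of $\GL_2$ on pairs by linear combinations.

\begin{lemma}\label{LemGens}
At a closed point $q=(A,B)$ of $V(J)$ we have $\mu(J_q)\leq n^2-\delta(q)$. If $\delta(q)=n$, then $J_q$ is generated by part of a regular system of parameters.
\end{lemma}
\begin{proof}
After acting by $\GL_2$, we may suppose that the minimal polynomial of $A$ has degree $\delta(q)$. The identities $\tr(X^j[X,Y])=0$, for $0\leq j<\delta(q)$, are syzygies on the $n^2$ entries of $[X,Y]$. They are linearly independent at $q$, which gives the bound. If $\delta(q)=n$, then the map $[A,-]$ has rank $n^2-n$. So the differentials of the entries of $[X,Y]$ at $q$ span a space of dimension at least $n^2-n\geq\mu(J_q)$.
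\end{proof}

\begin{lemma}\label{LemStrata}
For $1\leq e<n$ we have $\dim V_e\leq n^2+e-2$.
\end{lemma}
\begin{proof}
Fix a Jordan type with $s$ distinct, unspecified eigenvalues, and let $c$ be the dimension of the centralizer of a matrix of this type. These matrices form a set of dimension $n^2-c+s$. The centralizer of the Jordan form does not depend on the values of the eigenvalues. So the commuting pairs $(A,B)$ with $A$ of this type form an irreducible constructible set $\Omega$ of dimension $n^2+s$. The set $\Omega$ contains a pair with $\delta=n$: take for $B$ a matrix with the same Jordan blocks as $A$, but with different eigenvalues on different blocks.

Let $\Sigma$ be an irreducible component of $V_e$, and choose the type so that $\Omega\cap\Sigma$ is dense in $\Sigma$. Then $s\leq e$. As $\Omega\not\subseteq\Sigma$, we have $\dim\Sigma\leq n^2+s-1$. This settles the case $s<e$.

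If $s=e$, then $A$ is diagonalizable at a general point of $\Sigma$. So is $B$, because $\Sigma$ is stable under the connected group $\GL_2$. A general linear combination of $A$ and $B$ separates their joint eigenspaces, so there are exactly $e$ of them, and $B$ is a polynomial in $A$. Since $e<n$, some eigenspace has dimension at least two, and $c\geq e+3$. Therefore $\dim\Sigma\leq(n^2-c+e)+e\leq n^2+e-3$.
\end{proof}

\subsection{Blowup algebras}

\begin{theorem}\label{ThmBlowup}
In Setup \ref{SetupComm}, the ideal $J$ is of linear type, $\R(J)$ is a normal Cohen--Macaulay domain, and $\gr(J)$ is a normal Gorenstein domain. Moreover, $J$ is prime and $J^{(m)}=J^m$ for every $m$.
\end{theorem}
\begin{proof}
The properties in the first sentence descend from the algebraic closure, so to prove them we suppose that $K$ is algebraically closed.

Let $\fp\supseteq J$ be a prime, and let $e$ be the maximum of $\delta$ on $V(\fp)$. By Lemma \ref{LemGens}, $\mu(J_\fp)\leq n^2-e$. If $e=n$, this bound is $\Ht(J)\leq\Ht(\fp)$. If $e<n$, it is at most $\Ht(\fp)-2$ by Lemma \ref{LemStrata}. By Theorems \ref{ThmSCM} and \ref{ThmHSV}, the ideal $J$ is of linear type, $\R(J)$ is Cohen--Macaulay, and $\gr(J)\cong\Sym_{R/J}(J/J^2)$ is Gorenstein.

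The grading of $R$ makes $\gr(J)$ a positively graded $K$-algebra. Thus $\Spec\gr(J)$ is connected, and it is equidimensional of dimension $2n^2$. Its fiber over a closed point $q\in V(J)$ is an affine space of dimension $\mu(J_q)$. For $e<n$, the part over $V_e\smallsetminus V_{e-1}$ therefore has dimension at most
\[
(n^2+e-2)+(n^2-e)=2n^2-2.
\]
Over the locus $\delta=n$, the scheme $\Spec\gr(J)$ is a vector bundle on a smooth scheme, by Lemma \ref{LemGens}. By Serre's criterion $\gr(J)$ is normal, and hence it is a domain. Since $\gr(J)$ is reduced, all powers of $J$ are integrally closed, and so $\R(J)$ is normal.

Now let $K$ be arbitrary. As $\gr(J)$ is a domain, $J$ is prime and each $J^m/J^{m+1}$ is torsion-free over $R/J$. It follows by induction that $J$ is the only associated prime of $R/J^m$ for $m\geq1$.
\end{proof}

\subsection{Depth, regularity, and Hilbert functions}

\begin{theorem}\label{ThmNum}
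In Setup \ref{SetupComm}, the following hold for $m\geq1$.
\begin{enumerate}
\item $\depth(R/J^m)\geq\max\{n^2+n-m+1,\,n^2+1\}$, and $\depth(R/J^m)=n^2+1$ for $m\gg0$.
\item $2m-1\leq\reg(R/J^m)\leq2m-2+n^2-n$.
\item $\R(J)$ is defined over $R$ by linear forms with coefficients of degree at most $n^2-n$.
\end{enumerate}
\end{theorem}
\begin{proof}
(1) By \eqref{EqApprox} and Theorem \ref{ThmSCM}, $\depth(J^j/J^{j+1})\geq n^2+n-j$. This gives the first lower bound. A constant matrix $A$ satisfies $\tr(A[X,Y])=0$ if and only if it is scalar. So $\mu(J)=n^2-1$, and this is also the analytic spread of $J$, because $J$ is of linear type. Since $\gr(J)$ is Cohen--Macaulay, the minimum of $\depth(R/J^m)$ is $\dim(R)$ minus the analytic spread, and it is attained for all large $m$ \cite[Proposition 3.3]{EH}.

(2) Each nonzero $H_i$ is perfect of grade $n^2-n$. The self-duality of the Koszul complex on $n^2$ quadrics then gives
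\[
\Ext_R^{n^2-n}\big(H_i,R(-2n^2)\big)\cong H_{n-i}.
\]
The right side vanishes in degrees below $2(n-i)$. By local duality,
\begin{equation}\label{EqReg}
\reg(H_i)\leq n^2+n-2(n-i)=n^2-n+2i.
\end{equation}
In \eqref{EqApprox} the free module $S_j$ is generated in degree $2j$. Hence $\reg(J^j/J^{j+1})\leq n^2-n+2j$, which gives the upper bound. The lower bound holds because $J^m$ is generated in degree $2m$.

(3) Since $J$ is of linear type, the equations are given by the syzygies on the entries of $[X,Y]$. These are generated by the Koszul relations, whose coefficients are quadrics, and by lifts of generators of $H_1$. By \eqref{EqReg}, the latter can be chosen with coefficients of degree at most $n^2-n$.
\end{proof}

\begin{theorem}\label{ThmZ}
In Setup \ref{SetupComm}, the Hilbert functions of $H_i$ and of $R/J^m$ are independent of $K$.
\end{theorem}
\begin{proof}
Let $C_\ZZ=\Kos([X,Y])$ over $\ZZ[X,Y]$. Fix a prime number $p$, and localize at the ideal generated by $p$ and the variables. We apply Lemma \ref{LemDeform} with $z=p$ and $e=n^2+n$. Its first hypothesis is Theorem \ref{ThmSCM} over $\mathbb F_p$. By Theorem \ref{ThmBlowup}, the second only has to be checked at the prime generated by $p$ and the entries of $[X,Y]$. The map $[X,-]$ has rank $n^2-n$, and one of its minors of that size lies outside this prime. So Remark \ref{RemRank} applies.

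We conclude that the graded modules $H_i(C_\ZZ)$ are torsion-free over $\ZZ$. Hence $H_i=H_i(C_\ZZ)\otimes_\ZZ K$, and its Hilbert function is independent of $K$. By \eqref{EqApprox}, the same holds for each $J^j/J^{j+1}$, and so for $R/J^m$.
\end{proof}

\begin{thebibliography}{GHMN}

\bibitem[BM]{BM} R. Bezrukavnikov and I. Mirkovi\'c, \emph{Representations of semisimple Lie algebras in prime characteristic and the noncommutative Springer resolution}, Ann. of Math. (2) \textbf{178} (2013), 835--919.

\bibitem[BR]{BR} R. Bezrukavnikov and S. Riche, \emph{Affine braid group actions on derived categories of Springer resolutions}, Ann. Sci. \'Ec. Norm. Sup\'er. (4) \textbf{45} (2012), 535--599; arXiv:1101.3702.

\bibitem[BT]{BT} R. Bezrukavnikov and K. Tolmachov, \emph{Monodromic model for Khovanov--Rozansky homology}, J. Reine Angew. Math. \textbf{787} (2022), 79--124.

\bibitem[BK]{BK} M. Brion and S. Kumar, \emph{Frobenius splitting methods in geometry and representation theory}, Progr. Math., vol. 231, Birkh\"auser, 2005.

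\bibitem[Bro]{Bro} B. Broer, \emph{Line bundles on the cotangent bundle of the flag variety}, Invent. Math. \textbf{113} (1993), 1--20.

\bibitem[Cha]{Cha} J.-Y. Charbonnel, \emph{Projective dimension and commuting variety of a reductive Lie algebra}, arXiv:2006.12942.

\bibitem[DMN]{DMN} A. De Stefani, J. Monta\~no, and L. N\'u\~nez-Betancourt, \emph{Blowup algebras of determinantal ideals in prime characteristic}, arXiv:2109.00592.

\bibitem[EH]{EH} D. Eisenbud and C. Huneke, \emph{Cohen--Macaulay Rees algebras and their specialization}, J. Algebra \textbf{81} (1983), 202--224.

\bibitem[Ger]{Ger} M. Gerstenhaber, \emph{On dominance and varieties of commuting matrices}, Ann. of Math. (2) \textbf{73} (1961), 324--348.

\bibitem[Gin]{Gin} V. Ginzburg, \emph{Isospectral commuting variety, the Harish-Chandra $\mathcal D$-module, and principal nilpotent pairs}, Duke Math. J. \textbf{161} (2012), 2023--2111.

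\bibitem[GHMN]{GHMN} E. Gorsky, M. Hogancamp, A. Mellit, and K. Nakagane, \emph{Serre duality for Khovanov--Rozansky homology}, Selecta Math. (N.S.) \textbf{25} (2019), Paper No. 79.

\bibitem[HSV1]{HSV} J. Herzog, A. Simis, and W. V. Vasconcelos, \emph{Approximation complexes of blowing-up rings}, J. Algebra \textbf{74} (1982), 466--493.

\bibitem[HSV2]{HSV2} J. Herzog, A. Simis, and W. V. Vasconcelos, \emph{Koszul homology and blowing-up rings}, Commutative algebra (Trento, 1981), Lecture Notes in Pure and Appl. Math., vol. 84, Dekker, 1983, 79--169.

\bibitem[Kad]{Kad} Z. Kadyrsizova, \emph{Nearly commuting matrices}, J. Algebra \textbf{497} (2018), 199--218.

\bibitem[Knu]{Knu} A. Knutson, \emph{Some schemes related to the commuting variety}, J. Algebraic Geom. \textbf{14} (2005), 283--294.

\bibitem[KLT]{KLT} S. Kumar, N. Lauritzen, and J. F. Thomsen, \emph{Frobenius splitting of cotangent bundles of flag varieties}, Invent. Math. \textbf{136} (1999), 603--621.

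\bibitem[MT]{MT} T. S. Motzkin and O. Taussky, \emph{Pairs of matrices with property L. II}, Trans. Amer. Math. Soc. \textbf{80} (1955), 387--401.

\bibitem[Ric]{Ric} S. Riche, \emph{Geometric braid group action on derived categories of coherent sheaves}, with a joint appendix with R. Bezrukavnikov, Represent. Theory \textbf{12} (2008), 131--169.

\bibitem[SY]{SY} J. Sempliner and X. Yang, \emph{On the normality of the commuting scheme}, arXiv:2609.27360.

\bibitem[SXY]{SXY} A. Sheshmani, X. Xia, and B. Yuan, \emph{On the normality of commuting scheme for general linear Lie algebra}, arXiv:2505.13013.

\end{thebibliography}

\end{document}
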